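# Suprema of log-concave processes: comparison, convex hulls and dual Sudakov minoration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a universal factor, the expected supremum of every process whose finite-dimensional distributions are symmetric and log-concave. No independence or unconditionality is assumed. The main step is a comparison theorem: if the Laplace transform of a random vector $Y$ is dominated by that of a centred log-concave vector $X$, then $Y$ is dominated by $540X$ in the convex order. We also prove the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris.

## 1. Introduction

Chapter 9 of Barbe's monograph [2] studies $\sup_{t\in M}\langle t,X\rangle$ when $X$ has a log-concave density. In fixed dimension, and under a growth condition, its Proposition 9.2.1 shows that the far tail of this supremum is governed by a single half-space. The notes to that chapter raise the infinite-dimensional problem, where the proof breaks down. There one must first decide whether the supremum is finite, and how large it is. We show that half-spaces answer these questions too.

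Throughout, $C,c$ denote positive universal constants that may change from line to line. We write $U\preceq V$ if $\mathbb Ef(U)\le \mathbb Ef(V)$ for every convex $f:\mathbb R^n\to\mathbb R$. For $X$ with law $\mu$, put
$$\Lambda(t)=\log\mathbb Ee^{\langle t,X\rangle},\qquad \Lambda^*(v)=\sup_t\{\langle t,v\rangle-\Lambda(t)\}.$$

### Previous results

Zhang [21] recently proved Latała's conjecture on weak and strong moments. For every log-concave process and $p\ge1$,
$$\big\|\sup_t|X_t|\big\|_p\le \mathbb E\sup_t|X_t|+C\sup_t\|X_t\|_p .$$
This leaves the expected supremum as the unknown quantity.

For Gaussian processes it is given by Talagrand's majorizing measure theorem [19]. That theorem yields the Gaussian cases of Theorems A and B below; the convex-order formulation is due to van Handel [7]. The theory was extended to independent coordinates under regularity assumptions by Talagrand [20], Latała [9], and Latała and Tkocz [11]. Bednorz and Latała [3] settled the Bernoulli case, and Liu and Zadik [14] gave an information-theoretic proof. Recent preprints [22, 23] treat all independent symmetric coordinates with log-concave tails.

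Much less was known for dependent coordinates. Latała [10] proved Sudakov minoration for several invariant classes, and Bednorz, Martynek and Meller [4] have proposed a proof for unconditional vectors. Pathak and Zhivotovskiy [17] obtained a Gaussian-type lower bound when translations have quadratic entropy cost. Mendelson, Milman and Paouris [16] conjectured a dual Sudakov inequality for all symmetric log-concave measures. They proved it for ellipsoids and, up to logarithmic factors, for cubes. To my knowledge, no dimension-free description of the expected supremum was known for general log-concave vectors.

### New results

**Theorem A (comparison).** *Let $X$ be a centred log-concave random vector in $\mathbb R^n$. Let $Y$ be any random vector such that $\mathbb Ee^{\langle t,Y\rangle}\le\mathbb Ee^{\langle t,X\rangle}$ for all $t$. Then $Y\preceq540X$.*

For symmetric $X$ and $Y$, the hypothesis holds if the even moments, or the tails, of each $|\langle t,Y\rangle|$ are bounded by those of $|\langle t,X\rangle|$. The conclusion then compares all moments of all norms.

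**Theorem B (the expected supremum).** *Let $(X_t)_{t\in T}$ be a countable family with symmetric log-concave finite-dimensional distributions. Define*
$$\gamma=\inf\ \sup_{k\ge1}\|\xi_k\|_{\log(k+2)} .$$
*The infimum is over sequences $(\xi_k)$ in the $L_2$-closed linear span of the process such that every $X_t$ has the form $\sum_k\lambda_k\xi_k$ with $\sum_k|\lambda_k|\le1$. Then*
$$c\,\gamma\le\mathbb E\sup_{t\in T}|X_t|\le C\gamma .$$

So a union bound, followed by taking a convex hull, is always sharp. Together with Zhang's theorem, this shows that $\|\sup_t|X_t|\|_p$ is of order $\gamma+\sup_t\|X_t\|_p$ for every $p\ge1$. This is a dimension-free answer, up to constants, to the problem of [2, Chapter 9].

Let $Z_p$ be the convex body with support function $t\mapsto\|\langle t,X\rangle\|_p$. Let $N(A,B)$ be the least number of translates of $B$ that cover $A$.

**Theorem C (shifts and dual Sudakov minoration).** *Let $X$ have a symmetric log-concave law $\mu$, and let $K$ be a closed symmetric convex set with $\mu(K)>0$. For all $v\in\mathbb R^n$ and $p\ge1$,*
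$$\mu(v+6K)\ge\mu(K)^4e^{-5\Lambda^*(v)},\qquad N(Z_p,24K)\le\mu(K)^{-4}e^{5p}.$$

Taking $K=\{x:\|x\|\le2\mathbb E\|X\|\}$, so that $\mu(K)\ge1/2$, proves the conjecture of [16]. The primal Sudakov conjecture of [10] is not proved here.

### Sources of the ideas

From Zhang [21] I take the combination of displacement convexity with the resampling of a label of fixed law. Integral formulas over information-penalized couplings are in the spirit of [14]. The main new ingredients are a sequential construction giving Theorem D, an induction that deduces Theorem A from it, and a dimension-free rounding of fractional covers.

## 2. Tools

In Sections 2 and 3, $\mu$ is a compactly supported log-concave probability measure. Write $D(U)$ for the relative entropy of the law of $U$ with respect to $\mu$, and $I$ for mutual information. We use the chain rule, data processing, Pinsker's inequality, the Gibbs variational formula, and the convexity and weak lower semicontinuity of relative entropy.

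If $W$ takes finitely many values and $U_w$ has the law of $U$ given $W=w$, then
$$\sum_w\mathbb P(W=w)D(U_w)=D(U)+I(W;U).\tag{1}$$
The function $v\mapsto\min\{D(U):\mathbb EU=v\}$ is convex and lower semicontinuous, and its Legendre transform is $\Lambda$. Hence
$$\Lambda^*(v)=\min\{D(U):\mathbb EU=v\}.\tag{2}$$

**Displacement convexity** ([15], [1, §9.4]). Given $U_1,\dots,U_k$ of finite entropy and convex weights $p_j$, there is a coupling with
$$D\Big(\sum_jp_jU_j\Big)\le\sum_jp_jD(U_j).\tag{3}$$
The case $k=2$ is proved in this form in [21, Lemma 2.1]. The general case follows by induction and gluing.

**Strassen's theorem** [18]. If $U\preceq V$ are integrable, there is a coupling with $\mathbb E[V\mid U]=U$.

**Resampling.** Let $L$ take finitely many values. To *resample $L$ given $Z$* is to draw $L'$ from the conditional law of $L$ given $Z$, conditionally independently of all other variables. For any of these other variables $U$,
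$$(L',Z)\overset d=(L,Z),\qquad I(L';U)\le I(L;Z).\tag{4}$$

## 3. A translation theorem

A translate of $\mu$ may have infinite entropy. The following theorem provides a substitute: it moves the mean of $X_0$ while controlling both the entropy and the fluctuations.

**Theorem D.** *Let $D_0=D(X_0)$ and $D_1=D(X_1)$ be finite. There is a random vector $V$ with*
$$\mathbb EV=\mathbb EX_1,\qquad D(V)\le4D_0+5D_1,\qquad V-\mathbb EV\preceq6(X_0-\mathbb EX_0).$$

**Proof.** Let $\nu_j$ be the law of $X_j$.

*Step 1: an integral formula.* Let $\pi$ be a finitely supported probability measure on $\mathbb R^n$. For a law $\nu$ on $\operatorname{supp}\mu$ and $\tau\ge0$, define
$$G_\nu(\tau)=\max\big\{\mathbb E\langle\xi,U-\mathbb EU\rangle-\tau I(\xi;U):\ \xi\sim\pi,\ U\sim\nu\big\}.$$
The maximum over couplings exists by compactness. Fix a maximizer, and let $J_\nu(\tau)$ be its mutual information. The function $G_\nu$ is convex and Lipschitz, and $-J_\nu(\tau)$ is a subgradient at $\tau$.

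Let $R\ge\operatorname{diam}(\operatorname{supp}\mu)\max_{u\in\operatorname{supp}\pi}|u|$. Pinsker's inequality gives $\mathbb E\langle\xi,U-\mathbb EU\rangle\le R\sqrt{2I(\xi;U)}$. Therefore, for $b>0$,
$$G_\nu(0)-G_\nu(b)=\int_0^bJ_\nu(\tau)\,d\tau,\qquad0\le G_\nu(b)\le\frac{R^2}{2b}.\tag{5}$$

*Step 2: rigid pairs.* Consider two joint laws, of $(W,X_0)$ and of $(W,X_1)$, in which $X_j\sim\nu_j$ and $W$ has the same finitely supported law. Put $I_j=I(W;X_j)$. Call the pair *rigid* if every triple $(W,X_0,X_1)$ with these two marginals satisfies
$$I(W;X_0+X_1)\ge\tfrac14I_0+\tfrac34I_1 .$$
A constant $W$ gives a rigid pair.

Given a rigid pair, couple $X_0$ and $X_1$ conditionally on $W$ as in (3), with equal weights. By (1),
$$\tfrac14I_0+\tfrac34I_1\le I\Big(W;\frac{X_0+X_1}2\Big)\le\tfrac12(D_0+I_0+D_1+I_1).$$
So every rigid pair satisfies
$$I_1-I_0\le2(D_0+D_1).\tag{6}$$

*Step 3: extending a rigid pair.* Let $p_w=\mathbb P(W=w)$, and let $\nu_{j,w}$ be the law of $X_j$ given $W=w$. Fix $\pi$ and $\tau>0$, and put $\tau_0=\tau$, $\tau_1=3\tau$. Define a new pair with label $(W,\xi)$ as follows: given $W=w$, the law of $(\xi,X_j)$ is the chosen maximizer for $G_{\nu_{j,w}}(\tau_j)$. In both couplings, $\xi\sim\pi$ is independent of $W$. The information $I_j$ increases by $\sum_wp_wJ_{\nu_{j,w}}(\tau_j)$.

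We claim that the new pair is rigid. Take any joint realization, and condition on $W=w$. Put $Z=X_0+X_1$ and $\eta_w=I(\xi;Z)$, and resample $\xi$ given $Z$ to obtain $\xi'$. By (4) and optimality, for $j=0,1$,
$$\mathbb E\langle\xi',X_j-\mathbb EX_j\rangle-\tau_j\eta_w\le\mathbb E\langle\xi,X_j-\mathbb EX_j\rangle-\tau_jJ_{\nu_{j,w}}(\tau_j).$$
Add the two inequalities. The expectations cancel, because $(\xi',Z)\overset d=(\xi,Z)$. This leaves
$$\eta_w\ge\tfrac14J_{\nu_{0,w}}(\tau)+\tfrac34J_{\nu_{1,w}}(3\tau).$$
The claim now follows from the rigidity of the old pair and the chain rule $I(W,\xi;Z)=I(W;Z)+\sum_wp_w\eta_w$.

*Step 4: a nearly maximal pair.* By (6), $I_1-2I_0$ is bounded above on rigid pairs. Given $\varepsilon>0$, choose a rigid pair for which $I_1-2I_0$ is nonnegative and within $\varepsilon$ of its supremum. Then
$$I_1\le2(I_1-I_0)\le4(D_0+D_1).\tag{7}$$
By Step 3, for every $\pi$ and every $\tau>0$,
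$$\sum_wp_wJ_{\nu_{1,w}}(3\tau)\le2\sum_wp_wJ_{\nu_{0,w}}(\tau)+\varepsilon .$$
Integrate over $0<\tau<b$, use (5), and optimize in $b$. This gives
$$\sum_wp_wG_{\nu_{1,w}}(0)\le6\sum_wp_wG_{\nu_{0,w}}(0)+2R\sqrt\varepsilon\le6G_{\nu_0}(0)+2R\sqrt\varepsilon .\tag{8}$$
The last inequality follows by mixing the optimal couplings, which all have the same first marginal $\pi$.

*Step 5: construction of $V$.* Couple vectors $U_w\sim\nu_{1,w}$ as in (3), and put $V_\varepsilon=\sum_wp_wU_w$. Then $\mathbb EV_\varepsilon=\mathbb EX_1$. By (1) and (7),
$$D(V_\varepsilon)\le D_1+I_1\le4D_0+5D_1 .$$

Let $f(x)=\max_u\{\langle u,x\rangle-\beta(u)\}$, where $u$ ranges over a finite set. Let $\xi$ be a maximizing $u$ at the point $V_\varepsilon-\mathbb EV_\varepsilon$, and let $\pi$ be the law of $\xi$. By (8),
$$\begin{aligned}
\mathbb Ef(V_\varepsilon-\mathbb EV_\varepsilon)&=\sum_wp_w\mathbb E\langle\xi,U_w-\mathbb EU_w\rangle-\int\beta\,d\pi\\
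&\le6G_{\nu_0}(0)-\int\beta\,d\pi+2R\sqrt\varepsilon\\
&\le\mathbb Ef\big(6(X_0-\mathbb EX_0)\big)+2R\sqrt\varepsilon .
\end{aligned}$$
Here $R$ can be chosen to depend only on $f$ and $\mu$.

Let $V$ be a subsequential limit in law of $V_\varepsilon$ as $\varepsilon\to0$. The mean and the entropy bound pass to the limit. Every convex function is an increasing limit of functions $f$ as above, so the convex domination follows. ∎

## 4. Proof of Theorem C

Restricting to the span of its support, we may assume that $\mu$ has a density. We may also assume $\Lambda^*(v)<\infty$.

Suppose first that the support is compact. Apply Theorem D with $X_0\sim\mu(\cdot\mid K)$ and with $X_1$ a minimizer in (2). Testing the convex order with $\operatorname{dist}(\cdot,6K)$ shows that $V\in v+6K$ almost surely. Hence
$$-\log\mu(v+6K)\le D(V)\le-4\log\mu(K)+5\Lambda^*(v).$$

In general, $v$ is interior to the support, since $\Lambda^*(v)<\infty$ and hyperplanes have measure zero. The continuous functions
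$$t\mapsto\langle t,v\rangle-\log\int_{|x|\le R}e^{\langle t,x\rangle}\,d\mu(x)$$
decrease with $R$ and have compact superlevel sets for large $R$. Their suprema therefore decrease to $\Lambda^*(v)$. Apply the compact case to $\mu$ conditioned on $\{|x|\le R\}$, and let $R\to\infty$.

The covering bound follows by Talagrand's argument for the Gaussian case [13, §3.3]. We first show that $\Lambda^*(v/2)\le p$ for $v\in Z_p$ (compare [12]). If $\Lambda(t)\le p$, the inequality $|s|^p\le(p/e)^pe^{|s|}$ gives $\|\langle t,X\rangle\|_p\le2p$. Applying this to $pt/(p+\Lambda(t))$ gives $\|\langle t,X\rangle\|_p\le2(p+\Lambda(t))$ for all $t$, as required.

So each set $v/2+6K$ with $v\in Z_p$ has measure at least $\mu(K)^4e^{-5p}$. Take a maximal disjoint family of such sets. It has at most $\mu(K)^{-4}e^{5p}$ members, and the corresponding sets $v+24K$ cover $Z_p$. ∎

## 5. Proof of Theorem A

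The hypothesis forces $Y$ to be centred and to lie in the span of the support of $X$. We may therefore assume that $X$ has a density.

### 5.1. The main case

Suppose that the law $\mu$ of $X$ has compact support and that $Y$ takes finitely many values, with probabilities $\pi_1,\dots,\pi_m>0$. After a linear change of variables, $X$ has identity covariance. Put $\kappa=1/540$, and let $L$ denote a label with law $(\pi_i)$.

Let $\mathcal S$ be the set of $a=(a_1,\dots,a_m)\in(\mathbb R^n)^m$ such that
$$\mathbb Ee^{\langle t,a_L\rangle}\le e^{\Lambda(t)}\quad\text{for all }t.$$
Put $\mathcal P(a)=\mathbb E\Lambda^*(a_L)$. Every $a\in\mathcal S$ satisfies $\mathbb Ea_L=0$ and $\Lambda^*(a_i)\le\log(1/\pi_i)$. So $\mathcal S$ is bounded and $\mathcal P$ is finite on it. Also $0\in\mathcal S$.

Suppose that $a\in\mathcal S$, that $L'$ has the same law as $L$, and that $a''_i=\mathbb E[a_L\mid L'=i]$. Jensen's inequality and the Gibbs formula give, respectively,
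$$a''\in\mathcal S,\qquad\mathcal P(a'')\le I(L;L').\tag{9}$$

Let $\mathcal B(h)$ be the set of arrays $(\mathbb E[X\mid L=i])_i$, over all couplings of $L$ and $X$ with $I(L;X)\le h$. This set is convex and compact. We prove the following statement for every $h>0$:
$$a\in\mathcal S,\quad\mathcal P(a)\le h\quad\Longrightarrow\quad\kappa a\in\mathcal B(h/8).\tag{$H_h$}$$
Applied to the values of $Y$, it represents $\kappa Y$ in law as $\mathbb E[X\mid L]$. Jensen's inequality then gives $\kappa Y\preceq X$.

*Small $h$.* Near the origin, $\Lambda^*(x)\ge|x|^2/4$. For small $h$, the condition $\mathcal P(a)\le h$ thus forces all the $a_i$ to be small, and $1+\kappa\langle a_i,x\rangle$ is a probability density with respect to $\mu$. These densities average to $1$, have means $\kappa a_i$, and have entropies at most $\kappa^2|a_i|^2$. They define a coupling with information at most $4\kappa^2h\le h/8$.

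*From $(H_{h/8})$ to $(H_h)$.* Fix $a\in\mathcal S$ with $\mathcal P(a)\le h$. Put $\mathcal S'=\{a'\in\mathcal S:\mathcal P(a')\le h/8\}$. We claim that
$$\text{for every }a'\in\mathcal S'\text{ there is }a''\in\mathcal S'\text{ with }\kappa(a+a'-a'')\in\mathcal B(h/8).\tag{10}$$

By $(H_{h/8})$, there is a coupling with $\mathbb E[X\mid L]=\kappa a'_L$ and $I(L;X)\le h/64$. Put $v=6\kappa(a+a')$. Since $\Lambda^*$ is convex and vanishes at $0$, we have $\mathcal P(v)\le6\kappa\cdot9h/8$.

For each $i$, apply Theorem D with $X_0$ distributed as $X$ given $L=i$, and with $X_1$ a minimizer in (2) for $v_i$. Then apply Strassen's theorem conditionally on $L$. We obtain a triple $(L,X,V)$ with
$$\mathbb E[V\mid L]=v_L,\qquad\mathbb E[X\mid L,V]=\kappa a'_L+\frac{V-v_L}6=\frac V6-\kappa a_L .$$
By (1) and the entropy bound of Theorem D,
$$I(L;V)\le4I(L;X)+5\mathcal P(v)\le\frac h{16}+\frac h{16}=\frac h8 .$$

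Resample $L$ given $V$ to obtain $L'$, and put $a''_i=\mathbb E[a_L\mid L'=i]$. By (4) and (9), $a''\in\mathcal S'$ and $I(L';X)\le h/8$. Since $L'$ is independent of $X$ given $(L,V)$, and $(L',V)\overset d=(L,V)$,
$$\mathbb E[X\mid L'=i]=\mathbb E[V/6-\kappa a_L\mid L'=i]=\kappa(a_i+a_i'-a_i'').$$
This proves (10).

Starting from $a^{(0)}=0$, use (10) repeatedly to find $a^{(k)}\in\mathcal S'$ with
$$\kappa(a+a^{(k)}-a^{(k+1)})\in\mathcal B(h/8).$$
The average of the first $N$ of these arrays is $\kappa(a-a^{(N)}/N)$. Since $\mathcal S$ is bounded and $\mathcal B(h/8)$ is closed and convex, $\kappa a\in\mathcal B(h/8)$. This completes the induction.

### 5.2. Approximation

Keep $Y$ finitely valued, with log-Laplace transform $\Lambda_Y$, but let $X$ be general. Let $X_R$ be $X$ conditioned on $\{|X|\le R\}$ and then centred, with log-Laplace transform $\Lambda_R$. Fix $0<\theta<1$. We claim that, for all large $R$,
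$$\Lambda_Y(\theta t)\le\Lambda_R(t)\quad\text{for every }t.$$

Otherwise there are $R_k\to\infty$ and $t_k\neq0$ violating this inequality, with $t_k/|t_k|\to u$ and $|t_k|\to r\in[0,\infty]$. In each of the three cases below we use Fatou's lemma. Note that $\Lambda>0$ away from the origin.

- If $0<r<\infty$, then $\Lambda(ru)\le\Lambda_Y(\theta ru)\le\theta\Lambda(ru)$, and the middle term is finite. This is impossible.
- If $r=0$, write $e^{\Lambda_R(t)}-1=\mathbb E\psi(\langle t,X_R\rangle)$, where $\psi(s)=e^s-1-s\ge0$. Dividing by $|t_k|^2$ gives $\mathbb E\langle u,X\rangle^2\le\theta^2\mathbb E\langle u,Y\rangle^2$. This contradicts $\Lambda_Y\le\Lambda$ near $0$.
- If $r=\infty$, let $M$ be the largest value of $\langle u,Y\rangle$. Convexity gives $0<\Lambda(su)/s\le\theta M$ for all $s>0$. This contradicts $\Lambda_Y(su)/s\to M$ as $s\to\infty$.

Hence $\theta Y\preceq540X_R$ for large $R$. For Lipschitz convex test functions, let $R\to\infty$ and then $\theta\to1$.

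A general $Y$ is an $L_1$-limit of its conditional expectations on finite $\sigma$-fields, and these satisfy the hypothesis by Jensen's inequality. Finally, every convex function is an increasing limit of Lipschitz convex functions. ∎

## 6. Proof of Theorem B

If $\sup_k\|\xi_k\|_{\log(k+2)}\le1$, then for $u\ge e^2$,
$$\mathbb P\big(\sup_k|\xi_k|>u\big)\le\sum_k(k+2)^{-\log u}\le Cu^{-\log3}.$$
Since $\log3>1$, this gives the upper bound.

For the lower bound, Theorem A and linear programming duality give a fractional cover by half-spaces. Rounding it directly costs a factor that depends on the dimension. Lemmas 3 and 4 remove this dependence.

### 6.1. Notation and two standard facts

Until Section 6.4, $X$ is symmetric and log-concave in $\mathbb R^n$, with identity covariance. For $s\in\mathbb R^n$ and a finite set $S\subset\mathbb R^n$, put
$$\rho(s)=\mathbb P(|\langle s,X\rangle|>1),\qquad\rho(S)=\sum_{s\in S}\rho(s),$$
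$$S^\circ=\{x:|\langle s,x\rangle|\le1\text{ for all }s\in S\}.$$
Call a set *$\delta$-large* if it contains $S^\circ/1080$ for some finite $S$ with $\rho(S)\le\delta$. The intersection of a $\delta$-large set and a $\delta'$-large set is $(\delta+\delta')$-large.

The tail of $|\langle s,X\rangle|$ is log-concave, so $\rho(s/\lambda)\le\rho(s)^\lambda$ for $\lambda\ge1$. Consequently, if $\rho(s)\le e^{-r}$ with $r\ge1$, then for $p\ge1$,
$$\mathbb E(|\langle s,X\rangle|-1)_+\le e^{-r},\qquad\|\langle s,X\rangle\|_p\le1+p/r,\qquad|s|\le3.\tag{11}$$

Say that $f$ *has dimension at most $d$* if it factors through an orthogonal projection of rank at most $d$. Klartag [8] proved that an isotropic log-concave measure in dimension at most $d$, where $d\ge2$, has Poincaré constant at most $C\log d$. By [6], an $\ell$-Lipschitz function $f$ of dimension at most $d$ therefore satisfies
$$\mathbb P\big(|f(X)-\mathbb Ef(X)|>u\ell\sqrt{\log d}\big)\le Ce^{-cu}\qquad(u>0).\tag{12}$$

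### 6.2. Covering in a given dimension

**Lemma 1.** *Let $F\subset\mathbb R^n\setminus\{0\}$ be finite and nonempty. Let $\phi\ge0$ be convex with $\phi(y/540)\ge1$ on $F$, and let $\beta>2\mathbb E\phi(X)$.*

*(a) There is a finitely supported measure $\sigma$ with $\int\rho\,d\sigma\le\beta$ and $\sigma\{s:|\langle s,y\rangle|>1\}\ge1$ for all $y\in F$.*

*(b) There is a finite set $S$ with $\rho(S)\le\beta(1+\log|F|)$ and $S^\circ\cap F=\varnothing$.*

**Proof.** Consider covering $F$ by the sets $H_s=\{y\in F:|\langle s,y\rangle|>1\}$, with costs $\rho(s)$. Only finitely many distinct sets occur. Give each one the infimum of its costs; this changes the resulting bounds by an arbitrarily small amount.

By linear programming duality, the least cost of a fractional cover equals the largest mass of a measure $\omega$ on $F$ such that $\omega(H_s)\le\rho(s)$ for all $s$. Some $H_s$ equals $F$, so $\omega(F)\le1$.

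Let $Y$ be an independent random sign times a vector with law $\omega+(1-\omega(F))\delta_0$. The tails of $|\langle s,Y\rangle|$ are bounded by those of $|\langle s,X\rangle|$. Theorem A gives
$$\omega(F)/2\le\mathbb E\phi(Y/540)\le\mathbb E\phi(X).$$
This proves (a). Part (b) follows from Chvátal's theorem [5]: some cover costs at most $1+\log|F|$ times the fractional optimum. ∎

**Lemma 2.** *Let $d\ge2$ be an integer, and let $f$ be convex, $\ell$-Lipschitz and of dimension at most $d$. Then $\{f\le\mathbb Ef(X)+C\ell\log^2d\}$ is $1/d$-large.*

**Proof.** We may assume that $n\le d$, $\ell=1$ and $\mathbb Ef(X)=0$. Let $b=C\log^{3/2}d$. Let $F$ be the set of points $y$ of the grid $(3d)^{-1}\mathbb Z^n\cap[-d,d]^n$ with $f(y/540)>b+1$. Then $0\notin F$ by Jensen's inequality, and $|F|\le e^{Cd^2}$.

If the constant in $b$ is large enough, (12) makes $\mathbb E(f(X)-b)_+$ smaller than any prescribed universal multiple of $d^{-3}$. Lemma 1(b), with $\phi=(f-b)_+$, then gives $S$ with $\rho(S)\le1/(2d)$ and $S^\circ\cap F=\varnothing$. (If $F$ is empty, take $S$ empty.) By (11), $|s|\le3$ on $S$.

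Let $S'=S\cup\{e_i/(2d):i\le n\}$. By Chebyshev's inequality, $\rho(S')\le1/d$. For $x\in(S')^\circ$, choose a grid point $y$ with $|y-x/2|\le1/6$. Then $y\in S^\circ$, so $y\notin F$. Hence $f(x/1080)\le b+2$. ∎

### 6.3. Removing the dimension

**Lemma 3.** *Let $M\ge1$ be an integer. Let $g\ge0$ be convex and satisfy*
$$|g(x)-g(y)|\le\min\{|A(x-y)|,\ \ell|x-y|\},$$
*where $A$ is a matrix with $\|A\|_{\rm HS}^2\le M$, and $\ell\le2^{-8^{16M}}$. Then $\{g\le C(\mathbb Eg(X)+1)\}$ is $1/M$-large.*

**Proof.** Rotate coordinates so that $|Ax|^2=\sum_i\alpha_i^2x_i^2$ with $\alpha_i^2$ nonincreasing. Then $\alpha_i^2\le M/i$.

By the pigeonhole principle, for each $j\ge1$ there is an integer $k_j\in[4^jM,4^{j+1}M)$ such that $d_j=2^{8^{k_j}}$ satisfies
$$\sum_{d_j<i\le d_j^8}\alpha_i^2\le4^{-j}.$$
These numbers satisfy $d_1\le1/\ell$ and
$$M2^j\le\log_2d_j,\qquad d_j^8\le d_{j+1},\qquad\log_2d_{j+1}\le(\log_2d_j)^{16}.$$

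Let $Q_0$, $Q_j$ and $P_j$ be the projections onto the coordinates in $[1,d_1]$, $(d_j,d_j^8]$ and $(d_j^8,d_{j+1}]$, respectively. Here $1\le j\le J$, with $J$ chosen so that $d_{J+1}\ge n$. Put $P=\sum_jP_j$.

*The gaps.* We have
$$|g(x)-g(Px)|\le\ell|Q_0x|+\sum_j|AQ_jx| .\tag{13}$$
At $x=X$, the terms on the right have means at most $1$ and $2^{-j}$. So $\mathbb Eg(PX)\le\mathbb Eg(X)+2$.

The function $|AQ_jx|$ is $\sqrt{M/d_j}$-Lipschitz and has dimension at most $d_j^8$. By Lemma 2, it is at most $C2^{-j}$ on a $1/d_j$-large set. Similarly, $\ell|Q_0x|\le C$ on a $1/d_1$-large set.

*The blocks.* Let $B=\{x:|x_i|\le i\text{ for all }i>d_1\}$. By Chebyshev's inequality, $B$ is $1/d_1$-large and $\mathbb P(X\notin B)\le1/d_1$. Define
$$g_J=g,\qquad g_{j-1}(y)=\mathbb Eg_j(y+P_jX),\qquad\Delta_j(y,x)=g_j(y+P_jx)-g_{j-1}(y).$$
Write $P_{<j}=\sum_{i<j}P_i$ and $B_j=P_{<j}B$. Telescoping gives
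$$g(Px)=g_0(0)+\sum_j\Delta_j(P_{<j}x,x).\tag{14}$$

For fixed $y$, the function $\Delta_j(y,\cdot)$ is convex and $\sqrt M\,d_j^{-4}$-Lipschitz. It has dimension at most $d_{j+1}$, and $\mathbb E\Delta_j(y,X)=0$. As a function of $y$, it is $2\sqrt M$-Lipschitz for the supremum norm. In that norm, the box $B_j$ has a $1/d_j$-net with at most $e^{d_j^2}$ points. So (12) and a union bound give
$$\mathbb E\sup_{y\in B_j}|\Delta_j(y,X)|\le C\sqrt M\,d_j^{-2}\sqrt{\log d_{j+1}}+\frac{2\sqrt M}{d_j}\le C2^{-j}.$$

By Markov's inequality, some $x\in B$ satisfies
$$g(Px)+\sum_j\sup_{y\in B_j}|\Delta_j(y,x)|\le C(\mathbb Eg(X)+1).$$
By (14), it follows that $g_0(0)\le C(\mathbb Eg(X)+1)$.

By Lemma 2, the convex function $\sup_{y\in B_j}\Delta_j(y,\cdot)$ is at most $C2^{-j}$ on a $1/d_j$-large set. On the intersection of all the large sets above, (13) and (14) give the required bound on $g$. The total cost is at most $2/d_1+2\sum_j1/d_j\le1/M$. ∎

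**Lemma 4.** *Let $r\ge1$, and let $q$ be a finitely supported probability measure on $\{s:\rho(s)\le e^{-r}\}$. Put*
$$f_q(x)=e^r\int(|\langle s,x\rangle|-1)_+\,dq(s).$$
*Then $\{x:f_q(x/C)\le1\}$ is $(e^{-2r}/9)$-large.*

**Proof.** We reduce the number of atoms by sampling. Let $q'$ be the empirical measure of $N$ independent samples from $q$. For $b\ge0$ we have $(|u|-b)_+=(u-b)_++(-u-b)_+$, and $|s|\le3$ by (11). Symmetrization and the contraction principle [13, Theorem 4.12] therefore give
$$\mathbb E\sup_{|x|\le1,\ b\ge0}\Big|\int(|\langle s,x\rangle|-b)_+\,d(q-q')\Big|\le\frac C{\sqrt N}.$$
Only $b\le3$ matters in this supremum. By homogeneity in $(x,b)$, some realization of $q'$ satisfies
$$f_q(x)\le f_{q'}(x)+\ell|x|\quad\text{for all }x,\qquad\ell=Ce^r/\sqrt N .$$

Define
$$g(x)=\inf_z\{f_q(z)+f_{q'}(z)+\ell|x-z|\}.$$
This function is convex, nonnegative and $\ell$-Lipschitz, and $g(0)=0$. By (11), $\mathbb Eg(X)\le2$. It also satisfies $|g(x)-g(y)|\le|A(x-y)|$, where
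$$|Ax|^2=2e^{2r}\int\langle s,x\rangle^2\,d(q+q'),\qquad\|A\|_{\rm HS}^2\le M:=\lceil36e^{2r}\rceil .$$
In particular, the dimension of $g$ is at most $|\operatorname{supp}q|$.

The functions $f_q$ and $f_{q'}$ are convex and even. So, for every $z$,
$$3f_q(x/3)\le2f_q\Big(\frac{x-z}2\Big)+f_q(z)\le f_{q'}(x)+f_{q'}(z)+\ell|x-z|+f_q(z).$$
Hence
$$3f_q(x/3)\le f_{q'}(x)+g(x).\tag{15}$$

Apply this construction three times in succession, with sample sizes
$$N_1=\lceil\exp\exp(CM)\rceil,\qquad N_2=\lceil M\log^4N_1\rceil,\qquad N_3=\lceil M\log^4N_2\rceil .$$
We obtain measures $q_1,q_2,q_3$ and functions $g_1,g_2,g_3$.

If the constant in $N_1$ is large enough, Lemma 3 applies to $g_1$. For $i=2,3$, the function $g_i$ has dimension at most $N_{i-1}$ and Lipschitz constant at most $C/\log^2N_{i-1}$, so Lemma 2 applies. Thus each set $\{g_i\le C\}$ is $1/M$-large.

Finally, $N_3\le CM^5\le e^{Cr}$. For a large universal $\lambda$,
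$$\sum_{s\in\operatorname{supp}q_3}\rho(s/\lambda)\le N_3e^{-\lambda r}\le1/M .$$
So $\{x:f_{q_3}(x/\lambda)=0\}$ is $1/M$-large.

All the functions involved are convex, nonnegative and zero at the origin, so shrinking $x$ cannot increase them. On the intersection of the four large sets, three uses of (15) give $f_q(x/(27\lambda))\le C$. Shrinking once more reduces this bound to $1$. The total cost is $4/M\le e^{-2r}/9$. ∎

### 6.4. Conclusion

**Proposition 5.** *Let $X$ be symmetric and log-concave with identity covariance. For every norm on $\mathbb R^n$ there is a finite set $S$ with $\rho(S)\le1/10$ and*
$$\|x\|\le C\,\mathbb E\|X\|\,\max_{s\in S}|\langle s,x\rangle|\quad\text{for all }x.$$

**Proof.** Normalize so that $\mathbb E\|X\|=1$, and put $R=54000$. Let $F$ be a finite subset of the sphere $\{\|y\|=R\}$ that is a Euclidean $1/6$-net of it. Lemma 1(a), with $\phi=\|\cdot\|/100$, gives a fractional cover $\sigma$ of $F$ with $\int\rho\,d\sigma\le0.03$. In particular, $\sigma\{\rho>1/e\}<0.1$.

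For integers $r\ge1$, let $\sigma_r$ be the restriction of $\sigma$ to $\{e^{-r-1}<\rho\le e^{-r}\}$. Its mass is at most $e^r$, and only finitely many $\sigma_r$ are nonzero. Take the image of $e^{-r}\sigma_r$ under $s\mapsto s/2$, and complete it to a probability measure by an atom at $0$. Apply Lemma 4 to this measure, with $2r$ in place of $r$.

Let $S$ be the union of the resulting finite sets and of the atoms of $\sigma$ with $\rho=0$. Then $\rho(S)\le1/10$, and every $x\in S^\circ/C$ satisfies
$$e^r\int(|\langle s,x\rangle|/2-1)_+\,d\sigma_r\le1\quad\text{for all }r.$$
Consequently, for such $x$,
$$\sigma\{s:\rho(s)\le1/e,\ |\langle s,x\rangle|>4\}\le\sum_{r\ge1}e^{-r}<0.6 .$$

Suppose that some $x\in S^\circ/C$ has $\|x\|=8R$. Choose $y\in F$ with $|y-x/8|\le1/6$. If $\rho(s)\le1/e$, then $|s|\le3$, so $|\langle s,y\rangle|>1$ implies $|\langle s,x\rangle|>4$. Hence
$$\sigma\{s:|\langle s,y\rangle|>1\}<0.7,$$
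which contradicts the choice of $\sigma$. Since $S^\circ$ is convex and contains $0$, we conclude that $S^\circ/C\subset\{\|x\|<8R\}$. ∎

We can now prove the lower bound in Theorem B. Let $m=\mathbb E\sup_t|X_t|$; we may assume $0<m<\infty$. Put $p_k=2\log(k+2)$.

*Finite $T$.* Choose an orthonormal basis of the span of the process. This writes $X_t=\langle t,X\rangle$ with $X$ as in Proposition 5. Applying the proposition to the norm $\max_t|\langle t,x\rangle|$ gives
$$T\subset Cm\operatorname{conv}(S\cup-S).$$
List $S$ as $s_1,s_2,\dots$ in order of decreasing $\rho$. Then $\rho(s_k)\le1/(10k)\le1/(k+2)$, so $\|\langle s_k,X\rangle\|_{p_k}\le3$ by (11). Take $\xi_k=Cm\langle s_k,X\rangle$, completed by zeros.

*Countable $T$.* Apply the finite case to the first $N$ indices. This gives representations $X_t=\sum_k\lambda^N_{t,k}\xi^N_k$ with $\sum_k|\lambda^N_{t,k}|\le1$ and $\|\xi_k^N\|_{p_k}\le Cm$. Along a diagonal subsequence, $\xi^N_k\to\xi_k$ weakly in $L_2$ and $\lambda_{t,k}^N\to\lambda_{t,k}$ for all $t$ and $k$. By lower semicontinuity,
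$$\sum_k|\lambda_{t,k}|\le1,\qquad\|\xi_k\|_{p_k}\le Cm,\qquad\Big\|X_t-\sum_{k\le K}\lambda_{t,k}\xi_k\Big\|_{p_K}\le Cm\quad\text{for all }K.$$
Letting $K\to\infty$ shows that $\eta_t=X_t-\sum_k\lambda_{t,k}\xi_k$ satisfies $\|\eta_t\|_\infty\le Cm$.

Interlace the sequences $(2\xi_k)_k$ and $(2\eta_t)_{t\in T}$. The result is admissible in the definition of $\gamma$. Since $\log(2k+2)\le p_k$, it shows that $\gamma\le Cm$. ∎
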